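# Hyperkähler Kirwan surjectivity for Higgs bundles: the answer in every rank and degree

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $C$ be a smooth complex projective curve of genus $g\ge2$, with canonical bundle $K$. Let $X_{n,d}$ be the stack of semistable Higgs bundles of rank $n$ and degree $d$. Cohomology has rational coefficients. The ring $H^*(X_{n,d})$ is the gauge-equivariant cohomology of the space of semistable Higgs bundles, and the hyperkähler Kirwan map is
$$\kappa_{n,d}:H^*(\mathrm{Bun}_{n,d})\to H^*(X_{n,d}).$$
By [AB], its image is the *tautological ring*, generated by the Künneth components of the Chern classes of the universal bundle.

**Previous results.**

- For $\gcd(n,d)=1$ the map is surjective (Hausel–Thaddeus [HT] for $n=2$, Markman [Ma] in general). The Poincaré series $Q_n(t)$ of $X_{n,1}$ is known explicitly (Schiffmann [Sch], Mellit [Me]).
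- Daskalopoulos, Weitsman, Wentworth and Wilkin [DWWW] proved surjectivity and computed the Poincaré series for $(n,d)=(2,0)$. To my knowledge, rank two is the only non-coprime case settled so far.
- Cliff, Nevins and Shen [CNS] proved non-surjectivity for groups with disconnected centre. This does not apply to $GL_n$.
- For all $(n,d)$, Davison, Hennecart, Kinjo, Schiffmann and Vasserot [DHKSV] identified the tautological multiples of the fundamental class with the affinized BPS subspace of Borel–Moore homology. See [DH] for quivers. This describes a quotient of the tautological ring and does not decide whether $\kappa_{n,d}$ is onto.

We settle the question in all cases.

**Theorem A.** *The map $\kappa_{n,d}$ is surjective if and only if $\gcd(n,d)\le2$ or $n=3$.*

In degree zero, the theorem of [DWWW] therefore extends to rank 3 and is false in every rank $n\ge4$. The new cases of Theorem A are all those with $n\ge3$ and $\gcd(n,d)>1$.

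We also compute the Betti numbers in all the new surjective cases. Put
$$S^2Q=\tfrac12\big(Q(t)^2+Q(-t^2)\big),\qquad S^3Q=\tfrac16\big(Q(t)^3+3Q(t)Q(-t^2)+2Q(t^3)\big).$$

**Theorem B.** *If $\gcd(n,d)=2$, then*
$$P_t(X_{n,d})=Q_n+t^{(g-1)n^2}\big(S^2Q_{n/2}-Q_{n/2}\big).$$
*In rank three,*
$$P_t(X_{3,0})=Q_3+t^{8g-8}Q_1(Q_2-Q_1)+t^{12g-12}\big(S^3Q_1-Q_1\big).$$

For $n=2$ the first formula agrees with that of [DWWW].

Section 3 finds non-tautological classes on a singular fixed locus of the $\mathbb G_m$-action. Section 4 proves surjectivity by combining the diagonal method of Ellingsrud–Strømme, Beauville and Markman with classes modelled on Mumford's relations. Section 5 proves Theorem B.

**Conventions.** Write $(n,d)=m\alpha$ with $\alpha=(n_0,d_0)$ primitive. If $n_0=1$, tensor by a line bundle to make $d_0=0$. Put
$$X_k=X_{k\alpha},\qquad \delta(E)=n_0\deg E-d_0\operatorname{rk}E.$$
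The *class* of a bundle is its rank and degree. Semistable Higgs bundles with $\delta=0$ form an abelian category whose morphisms have constant rank, and "subobject" refers to this category. The *components* of a cohomology class are its Künneth components along $C$. Fix $x\in C$.

Apart from $\mathrm{Bun}$, all our stacks are quotient stacks of finite type. Their cohomology, with or without supports, is finite-dimensional in each degree.

## 2. Three topological lemmas

**Lemma 1.** *Let $q:T'\to T$ be smooth and projective of relative dimension $k$. Let $S'\subset T'$ be closed and meet each fibre in at most one point, and put $S=q(S')$. Then $q_*:H^{*+2k}_{S'}(T')\to H^*_S(T)$ is an isomorphism, and $h|_{S'}=e(T_q)\cdot(q_*h)|_S$.*

*Proof.* Since $q^!\mathbb Q=\mathbb Q[2k]$, both groups are the cohomology of the $!$-restriction of $\mathbb Q_T$ to $S$. After base change to $S$, the subset $S'$ is a section, and $h$ becomes $q_*h$ times its Thom class. ∎

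Let $\phi:\mathcal A\to\mathcal B$ be a map of vector bundles on a stack $Z$. We call $N=\ker\phi\subset\mathcal A$ a *cone* of virtual rank $r=\operatorname{rk}\mathcal A-\operatorname{rk}\mathcal B$. Its *dual* is $N^\vee=\ker\phi^*\subset\mathcal B^*$. A subscript $\times$ removes the zero section. The next lemma is a case of Fourier–Sato duality.

**Lemma 2.** *$H^*(N,N_\times)\cong H^{*-2r}(N^\vee,N^\vee_\times)$ as $H^*(Z)$-modules.*

*Proof.* Let $\pi$ denote projections to $Z$, so that $H^*(N,N_\times)=H^*(Z,\pi_!\mathbb Q_N)$. Put
$$D=\{(v,w):\operatorname{Re}\langle w,\phi v\rangle\ge0\}\subset\mathcal A\oplus\mathcal B^*.$$
The fibres of $D\to\mathcal A$ are full vector spaces over $N$ and closed half-spaces elsewhere. A closed half-space has no compactly supported cohomology. Hence $\pi_!\mathbb Q_D=\pi_!\mathbb Q_N[-2\operatorname{rk}\mathcal B]$. By symmetry it also equals $\pi_!\mathbb Q_{N^\vee}[-2\operatorname{rk}\mathcal A]$. ∎

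A *chain* is a Higgs bundle $E=\bigoplus V_i$ with $\theta(V_i)\subset V_{i+1}\otimes K$. Its semistability can be tested on subchains. Let $T$ be open in a stack of one of two kinds:

1. semistable chains $V_0\to V_1\otimes K$ with $\delta=0$;
2. objects $E\in X_m$ with a subspace $W\subset E_x$ of fixed dimension.

Fix a numerical type of subobject $E'\subset E$, graded in case 1 and containing $W$ in case 2. Invariant subsheaves of this type are saturated by semistability, so they form a proper family over $T$. Let $S\subset T$ be its closed image. Assume:

$(*)$ For $E\in S$ the subobject $E'$ is unique, and $E'\oplus E/E'$ lies in $T$.

Let $Z$ be the stack of pairs $(E',E'')$ of this type with $E'\oplus E''\in T$. Let $N\to Z$ be the stack of *opposite* extensions $0\to E''\to E\to E'\to0$, with a lift of $W$ in case 2. These are classified by $\mathbb H^1$ of the respective complexes
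$$\textstyle\bigoplus_i\mathcal Hom(V_i',V_i'')\to\mathcal Hom(V_0',V_1'')\otimes K,\qquad \mathcal Hom_W(E',E'')\to\mathcal Hom(E',E'')\otimes K,\tag{1}$$
where $\mathcal Hom_W$ consists of the maps killing $W$.

Uniqueness in $(*)$ gives $\mathbb H^0=0$, so $N$ is a cone whose dual has fibres $(\mathbb H^2)^*$. In case 2, Serre duality and Riemann–Roch give
$$N^\vee=\operatorname{Hom}_{\rm Higgs}(E'',E'),\qquad r=\big((2g-2)\operatorname{rk}E'+\dim W\big)\operatorname{rk}E''.\tag{2}$$

Since $T$ is open, $N$ maps to $T$. Only split extensions land in $S$. Indeed, as the extension class is scaled to zero, a subobject of the given type must tend to $E'$, so it projects isomorphically onto $E'$.

**Lemma 3.** *Pullback $H^*_S(T)\to H^*(N,N_\times)$ is an isomorphism.*

*Proof.* Write $T=[R/G]$, where $R$ parametrises objects with a basis of $H^0(E(k))$ for $k\gg0$, graded in case 1. Splitting the basis according to $E',E''$ gives a cocharacter of $G$, with parabolics $P^\pm$ and Levi subgroup $L$.

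Then $Z=[R^0/L]$ for a union $R^0$ of connected components of the fixed locus. Let $R^\pm$ be its attracting and repelling sets. The stack $[R^+/P^+]$ parametrises pairs $E'\subset E$, and $[R^-/P^-]=N$. Braden's hyperbolic localization theorem [Br, DG] says that restriction
$$H^*_{L,R^+}(R)\to H^*_{L,R^0}(R^-)$$
is an isomorphism.

Apply Lemma 1 to the bundle $[R/P^+]\to T$ and its closed substack $[R^+/P^+]$. This identifies the left side with a shift of $H^*_S(T)$. The base change of this bundle to $N$ contains $[R^-/L]$ as an open substack, and the preimage of $[R^+/P^+]$ is $[R^0/L]$. Lemma 1 and excision identify the right side with the same shift of $H^*(N,N_\times)$. These Gysin maps commute with base change. ∎

## 3. Failure of surjectivity

Assume $m\ge4$ if $n_0=1$, and $m\ge3$ if $n_0\ge2$. Suppose, for a contradiction, that $\kappa_{n,d}$ is surjective.

### 3.1 Passing to chains

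**Lemma 4.** *Let $\mathcal C$ be the stack of semistable chains with prescribed classes of the $V_i$, adding up to $(n,d)$. Then $H^*(\mathcal C)$ equals the subring $\mathrm{Taut}(\mathcal C)$ generated by the components of the $c(V_i)$.*

*Proof.* Write $X_m=[R/G]$ as above, and let $\mathbb G_m$ scale $\theta$. A grading of the basis determines a Levi subgroup $L$ and a central torus $U\cong\mathbb G_m$ with $L\times\mathbb G_m=L\times U$. For the appropriate grading, $\mathcal C$ is open and closed in $[R^U/L]$.

Tautological classes lift equivariantly. By Leray–Hirsch, $H^*_{L\times U}(R)$ is generated by these lifts and $H^*(B(L\times U))$. By Grothendieck–Riemann–Roch (GRR), all these generators restrict into
$$\mathrm{Taut}(\mathcal C)[t]\subset H^*(\mathcal C)[t],\qquad \mathbb Q[t]=H^*(BU).$$

Let $h\in H^*(\mathcal C)$. By the localization theorem [Qu], $eh$ lies in the image of restriction for the Euler class $e$ of some representation of $L\times U$ without $U$-invariants. The leading coefficient of $e$ in $t$ is a nonzero constant. Taking the leading coefficient of $eh$ gives $h\in\mathrm{Taut}(\mathcal C)$. ∎

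Let $\alpha_+$ and $\alpha_-$ be the unique classes with $\delta(\alpha_\pm)=\pm1$ and ranks $a,b\in[1,n_0]$ respectively. If $n_0=1$ then $\alpha_++\alpha_-=2\alpha$, and otherwise $\alpha_++\alpha_-=\alpha$. Dualising Higgs bundles interchanges $a$ and $b$, so assume $a\ge b$. Then either $a>b$ and $n_0\ge3$, or $a=b=1$ and $n_0\le2$.

From now on $\mathcal C$ is the stack of semistable chains $V_0\to V_1\otimes K$ with
$$[V_0]=\alpha_++\alpha,\qquad [V_1]=\alpha_-+\alpha.$$
The total class is $4\alpha$ if $n_0=1$ and $3\alpha$ otherwise. If $m$ is larger, set $V_2=0$ and place the remaining multiple of $\alpha$ in $V_3$. The resulting chain stack is $\mathcal C\times\mathrm{Bun}^{ss}$. So in all cases Lemma 4 gives
$$H^*(\mathcal C)=\mathrm{Taut}(\mathcal C).\tag{3}$$

### 3.2 Removing unstable bundles and dualising

A bundle with $\delta=1$ is stable exactly when all proper subsheaves have $\delta\le0$. A bundle with $\delta=-1$ is stable exactly when all nonzero subsheaves have $\delta\le-1$.

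For a chain in $\mathcal C$, subsheaves of $V_1$ have $\delta\le0$. A nonzero one with $\delta=0$ is saturated, and its rank is a multiple of $n_0$ smaller than $2n_0$. It is therefore stable of class $\alpha$. It is unique, because the sum of two such subsheaves again has $\delta=0$. Dually, if $V_0$ is not stable, it has a unique quotient of class $\alpha$, and this quotient is stable.

Apply Lemma 3 first to the locus where $V_1$ is unstable. Then apply it, in the complement, to the locus where $V_0$ is unstable. In (1) we have $V_0'=0$ in the first case and $V_1''=0$ in the second. So in both cases $N$ is a vector bundle.

In both cases $Z$ has a factor $\mathrm{Bun}^s_\alpha$, which is a variety times $B\mathbb G_m$, and this $\mathbb G_m$ acts on $N$ with weight $\pm1$. As in [AB], the Euler class of $N$ is therefore not a zero divisor, and $H^*_S(T)\to H^*(T)$ is injective. It follows that $H^*(\mathcal C)\to H^*(\mathcal C^\circ)$ is surjective, where $\mathcal C^\circ$ is the locus on which $V_0$ and $V_1$ are both stable.

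For stable $V_0,V_1$, the chain is semistable exactly when $\theta\ne0$. Thus $\mathcal C^\circ=N_\times$, where now
$$N=\operatorname{Hom}(V_0,V_1\otimes K)\quad\text{over}\quad Z=\mathrm{Bun}^s_{\alpha_++\alpha}\times\mathrm{Bun}^s_{\alpha_-+\alpha}.$$
By (3), $H^*(Z)\to H^*(N_\times)$ is surjective. By Serre duality,
$$\mathcal W:=N^\vee_\times=\{(V_0,V_1,\ 0\ne\omega:V_1\to V_0)\}.$$

The stack $Z$ is a projective variety times $B\mathbb G_m^2$. Let $u$ be the difference of the two equivariant parameters. Then $H^*(Z)$ is free over $\mathbb Q[u]$. Each of $N_\times$ and $\mathcal W$ is a projective variety times $B\mathbb G_m$, and $u$ is nilpotent on it.

Hence the $u$-torsion submodule of $H^*(N,N_\times)$ is the cokernel of $H^*(Z)\to H^*(N_\times)$, and likewise for $N^\vee$. By Lemma 2, $H^*(Z)\to H^*(\mathcal W)$ is surjective. By [AB], we conclude:
$$H^*(\mathcal W)\text{ is generated by the components of }c(V_0)\text{ and }c(V_1).\tag{4}$$

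### 3.3 Classes that extend from the degeneracy locus

Let $\mathcal W_1\subset\mathcal W$ be the locus where $\omega$ is not injective. There the image $L$ of $\omega$ has $\delta\ge0$ by stability of $V_1$, and its saturation has $\delta\le0$ by stability of $V_0$. So $L$ is a subbundle of class $\alpha$, and we have nonsplit extensions
$$0\to L\to V_0\to A\to0,\qquad 0\to B\to V_1\to L\to0.$$
By the stability criteria above, $A,L,B$ are stable, of classes $\alpha_+,\alpha,\alpha_-$.

Conversely, any such nonsplit extensions are stable. For example, a subsheaf of $V_0$ with $\delta\ge1$ must surject onto $A$ and meet $L$ in $0$ or $L$. The projective bundle formula now gives
$$H^*(\mathcal W_1)=H^*\big(\mathrm{Bun}^s_{\alpha_+}\times\mathrm{Bun}^s_\alpha\times\mathrm{Bun}^s_{\alpha_-}\big)/(e_+,e_-).\tag{5}$$
Here $e_\pm$ are the Euler classes of $\operatorname{Ext}^1(A,L)$ and $\operatorname{Ext}^1(L,B)$. These are vector bundles of ranks $(g-1)an_0+1$ and $(g-1)bn_0+1$.

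The locus $\mathcal W_1$ is the zero set of
$$s=\Lambda^{n_0+1}\omega\in\operatorname{Hom}(\Lambda^{n_0+1}V_1,\Lambda^{n_0+1}V_0).$$
Allowing poles along a large divisor of $C$, regard $s$ as a section of a Hermitian vector bundle on $\mathcal W$. Let $\widehat{\mathcal W}$ be the closure of the graph of $s/|s|$ in the sphere bundle, and let $\partial$ be the preimage of $\mathcal W_1$. Scalars act trivially here, so these are compact spaces times $B\mathbb G_m$.

The map $\widehat{\mathcal W}\to\mathcal W$ is proper and is a homeomorphism off $\mathcal W_1$. So $H^*(\mathcal W,\mathcal W_1)=H^*(\widehat{\mathcal W},\partial)$. Comparing connecting homomorphisms shows that every class in the ideal
$$J=\ker\big(H^*(\mathcal W_1)\to H^*(\partial)\big)$$
extends to $\mathcal W$. By (4),
$$J\text{ lies in the subring generated by the components of }c(A)c(L)\text{ and }c(B)c(L).\tag{6}$$

Every point of $\partial$ is a nonzero holomorphic map $\omega_0:B\to A$, embedded through
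$$\Lambda^{n_0+1}V_1\twoheadrightarrow B\otimes\det L\to A\otimes\det L\hookrightarrow\Lambda^{n_0+1}V_0.$$
This can be checked at each point of $C$. Linear maps converging to a map of rank $n_0$ have the form $\operatorname{diag}(1_{n_0},\omega')$ in convergent bases, with $\omega'\to0$. Their $(n_0+1)$-st exterior power is $\omega'+O(|\omega'|^2)$, which proves the claim.

### 3.4 The contradiction

**Case $a>b$.** If $\omega_0$ were not injective, its image would have $\delta=0$ and rank strictly between $0$ and $n_0$. So it is injective. Its image is saturated, since otherwise the saturation would be a proper subsheaf of $A$ with $\delta\ge n_0-1>0$.

Thus $A/B$ is a vector bundle of rank $a-b<a$ on $\partial\times C$, and
$$\rho=\int_Cc_a(A-B)\in J.$$

Let $\sigma,\varepsilon$ be the generators of $H^*(S^{2a-2}\times S^1)$ of degrees $2a-2$ and $1$. Choose $0\ne\gamma\in H^1(C)$. By [AB], $H^*(\mathrm{Bun})$ is free on the positive-degree components of the Chern classes. So we can define a ring homomorphism by
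$$c(A)\mapsto1+(\deg A)\,\mathrm{pt}+\varepsilon\gamma+\sigma\,\mathrm{pt},\qquad c(L)\mapsto1+d_0\,\mathrm{pt}-\varepsilon\gamma,\qquad c(B)\mapsto1+(\deg B)\,\mathrm{pt}+\varepsilon\gamma.$$

The target vanishes in degrees $\ge2a$, and the homomorphism factors through (5):

- Unstable bundles of rank $a$ have codimension at least $(g-1)(a-1)+1\ge a$. So the relations for $A$ have degree at least $2a$.
- The classes of $L$ and $B$ map into $\mathbb Q\oplus\mathbb Q\varepsilon$, and their relations have degree at least 2.
- The classes $e_\pm$ have degree greater than $2a$.

The subring in (6) maps into $\mathbb Q\oplus\mathbb Q\sigma$. But $\rho\mapsto\sigma$, and a component of $c_1(L)$ maps to $\varepsilon$. So an element of $J$ maps to $\sigma\varepsilon$, contradicting (6).

**Case $a=b=1$.** Put $k=\deg A-\deg B=2/n_0$. Take an integral symplectic basis $\gamma_1,\dots,\gamma_{2g}$ with $\gamma_i\gamma_{i+g}=\mathrm{pt}$, and write
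$$c_1(A\otimes B^{-1})=\zeta+\sum\xi_i\gamma_i+k\,\mathrm{pt}.$$
On $\partial$, this class is pulled back from the universal divisor over $\mathrm{Sym}^kC$, through the zeros of $\omega_0$.

The product $\rho=\zeta\xi_1\xi_2$ vanishes on $\mathrm{Sym}^kC$. For $k=1$ this holds by dimension. For $k=2$, the class $\zeta$ is dual to the curve $x+C$, on which $\xi_1\xi_2=\pm\gamma_{g+1}\gamma_{g+2}=0$. Hence $\rho\in J$.

Let $\eta,\varepsilon_1,\dots,\varepsilon_4$ generate $H^*(S^2\times(S^1)^4)$. Put $\nu=\varepsilon_1\gamma_1+\varepsilon_2\gamma_2$ and $\lambda=n_0(\varepsilon_3\gamma_1+\varepsilon_4\gamma_2)$. Twisting fixed stable bundles by families of line bundles gives a homomorphism with
$$\operatorname{ch}A\mapsto(1+\eta)\big(1+(\deg A)\mathrm{pt}+\lambda+\nu\big),\qquad \operatorname{ch}L\mapsto n_0+d_0\mathrm{pt}-\lambda,\qquad \operatorname{ch}B\mapsto1+(\deg B)\mathrm{pt}+\lambda.$$
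Since $\gamma_1\gamma_2=0$, GRR gives $e_+\mapsto(-\eta)^{(g-1)n_0+1}=0$ and $e_-\mapsto0$. So the homomorphism factors through (5).

The subring in (6) maps into the ring generated by $\eta,\varepsilon_1,\varepsilon_2,\eta\varepsilon_3,\eta\varepsilon_4$. As $\eta^2=0$, that ring does not contain $\eta\varepsilon_1\varepsilon_2\varepsilon_3\varepsilon_4$. But this element is the image of a multiple of $\rho$, contradicting (6).

This proves the "only if" part of Theorem A.

## 4. Surjectivity

Let $\pi:\mathcal P_m\to X_m$ be the bundle of lines $\ell\subset E_x$. Let $\mathcal S\subset\mathcal P_m$ be the closed locus where $\ell$ lies in a proper subobject of $E$.

### 4.1 Reduction to classes supported on $\mathcal S$

We use the following theorem of Lee and Lee [LL]. *For generic weights, the cohomology of the moduli space of stable strongly parabolic Higgs bundles with a full flag at $x$ is generated by the components of the Chern classes of a universal bundle and the Chern classes of the flag quotients.*

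They assume that rank and degree are coprime. This is no restriction, since Hecke modification along the flag shifts the weights, changes the degree by one, and preserves the moduli space and this subring. The statement passes to the stack, which is the moduli space times $B\mathbb G_m$. Flags are used in a similar way in [DH].

**Proposition 5.** *$H^*(X_m)$ is spanned by tautological classes and $\pi_*H^*_{\mathcal S}(\mathcal P_m)$.*

*Proof.* Let $X^{par}$ be the stack of semistable $K(x)$-twisted Higgs bundles of class $m\alpha$, with a full flag in $E_x$ for which the residue is strictly triangular. The residue is a section of the bundle $\mathfrak n$ of strictly triangular endomorphisms. Its zero locus is the flag bundle $\mathrm{Fl}\to X_m$.

Choose generic weights $1\gg w_1\gg w_2>\dots>w_n>0$, where $w_1$ is the weight of the line $\ell$ in the flag. The parabolically stable objects are exactly the points of $X^{par}$ where no proper invariant subbundle with $\delta=0$ contains $\ell$.

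Given $h\in H^*(X_m)$, multiply its pullback to $\mathrm{Fl}$ by the pulled-back Thom class in $H^*_{\mathrm{Fl}}(X^{par})$. This gives a class on $X^{par}$ whose restriction to $\mathrm{Fl}$ is $e(\mathfrak n)h$. By [LL], it agrees with a tautological class on the stable locus.

So $e(\mathfrak n)h$ is a tautological class plus a class supported over $\mathcal S$. Push forward to $X_m$ through $\mathcal P_m$, and use that $e(\mathfrak n)$ has fibre integral $\pm n!$. ∎

### 4.2 Tautological classes with prescribed support

Let $y$ be a variable point of $C$. For $K(y)$-twisted Higgs bundles put
$$\mathrm{RHom}(F,G)=R\Gamma\big[\mathcal Hom(F,G)\to\mathcal Hom(F,G)\otimes K(y)\big].$$
Serre duality gives $\mathrm{RHom}(F,G(-y))=\mathrm{RHom}(G,F)^\vee[-2]$. In families, GRR gives
$$-\operatorname{ch}\mathrm{RHom}(F,G)=-\operatorname{ch}\mathrm{RHom}(F,G(-y))=(2g-2)\operatorname{ch}\operatorname{Hom}(F_x,G_x)+\operatorname{ch}\operatorname{Hom}(F_y,G_y).\tag{7}$$

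Let $Y\to C$ be the fine relative moduli space of stable $K(y)$-twisted Higgs bundles $\mathcal F$ of class $\alpha$. It is smooth of relative dimension $r+1$, where $r=(2g-1)n_0^2$.

We compactify $Y$ as in [Ma]. View $\mathcal F$ as a one-dimensional sheaf on the ruled surface $\mathbb P(\mathcal O\oplus K(y))$. Choose a polarization for which its multiplicity and Euler characteristic are coprime. Simpson's relative moduli space is then projective and fine. Let $\overline Y\to C$ be a resolution of the closure of $Y$ in it, isomorphic over $Y$.

Boundary points give stable sheaves meeting the divisor at infinity. The complex $\mathrm{RHom}(\mathcal F,G)$ extends over $\overline Y$ as $\mathrm{RHom}$ on the surface. The class $\operatorname{ch}\mathcal F$ extends to $\overline Y\times C$ by derived direct image.

Let $T$ be a stack over $C$ and $\mathcal K$ a perfect complex on $\overline Y\times_CT$. Define the Laurent series
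$$e_z(\mathcal K)=\sum_ic_i(-\mathcal K)\,z^{-\operatorname{rk}\mathcal K-i},$$
which is multiplicative in $\mathcal K$. For a polynomial $\tau$ in the components of the Chern character, put
$$\mu(\tau,\mathcal K)=[z^{-1}]\ \mathrm{pr}_*\Big(\tau(e^{-z}\operatorname{ch}\mathcal F)\,e_z(\mathcal K)\Big)\in H^*(T).$$
Here $\mathrm{pr}_*$ is the Gysin map into $\overline Y\times T$ given by the diagonal of $C$, followed by integration over $\overline Y$. It commutes with base change in $T$. These classes have two basic properties.

- In our applications $T$ is a Grassmann bundle over $X_m\times C$. By GRR, $\mu$ is then *tautological*: it is a polynomial in tautological classes of $X_m$, classes from $C$, and Chern classes of the universal subspace.
- Over an open part of $T$ where $\mathcal K$ has fibrewise cohomology only in degree 1, the series $e_z$ is a polynomial, so $\mu$ vanishes there.

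Now let $F$ be a family of stable objects of class $\alpha$ over $T$. It defines a section $\Gamma$ of $\mathrm{pr}$, and $F=\Gamma^*\mathcal F\otimes\mathcal L$ for a line bundle $\mathcal L$. Put $u=c_1(\mathcal L)$. Modulo polynomials in $z$,
$$e_z(\mathrm{RHom}(\mathcal F,F))\equiv\frac{[\Gamma]}{z+u},\qquad e_z(\mathrm{RHom}(\mathcal F,F(-y)))\equiv(-1)^{r+1}\frac{[\Gamma]}{z+u}.\tag{8}$$

It suffices to check this for $T=Y\times B\mathbb G_m$. By stability, the first complex has the form $[\mathcal K^0\to\mathcal K^1]$. The section of $\mathcal K^1(1)$ on $\mathbb P(\mathcal K^0)$ vanishes scheme-theoretically on a copy of $\Gamma$, which has the expected codimension, and $\mathcal O(-1)=\mathcal L$ there. Pushing forward gives $c_{r+1+j}(\mathcal K^1-\mathcal K^0)=(-u)^j[\Gamma]$ for $j\ge0$. The second formula follows from the same argument for $\mathrm{RHom}(F,\mathcal F)$ and Serre duality.

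Consequently, suppose $\mathcal K$ is the sum of one of the complexes in (8) and a complex $\mathcal K'$ with $e_z(\mathcal K')$ polynomial. Then, with the sign from (8),
$$\mu(\tau,\mathcal K)=\pm\,\tau(F)\,e\big(-\mathcal K'|_{\mathcal F=F}\big).\tag{9}$$

### 4.3 The case $m=2$

Let $\mathcal G\to X_2\times C$ be the bundle of $n_0$-dimensional subspaces $W\subset E_y$. Let $\Sigma\subset\mathcal G$ be the locus where $W$ is the fibre of a subobject $F_1$. This subobject is unique because morphisms have constant rank. Write $\Sigma_x\subset\mathcal G_x$ for the fibres over $y=x$, and put $H=H^*_{\Sigma_x}(\mathcal G_x)$.

Lemma 3 applies with $Z=X_1\times X_1$. By (2), the virtual rank is $r$, and $N^\vee_\times\to Z$ is the diagonal $X_1\to Z$. Lemma 2 gives
$$H^k\cong I^{k-2r},\qquad I=\ker\big(H^*(X_1\times X_1)\to H^*(X_1)\big).\tag{10}$$

On $\mathcal G$ put $E^W=\ker(E\to E_y/W)$, a $K(y)$-twisted Higgs bundle, and let $\mathcal K=\mathrm{RHom}(\mathcal F,E^W)$.

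- A nonzero element of $H^0(\mathcal K)$ embeds $\mathcal F$ as a subobject of $E$ with fibre $W$.
- A nonzero element of $H^2(\mathcal K)^*=\operatorname{Hom}(E^W(y),\mathcal F)$ restricts to a nonzero map $E\to\mathcal F$, since $\mathcal F$ is pure. By stability this map is surjective. It kills $W$, so its kernel is a subobject with fibre $W$.

Neither can happen at the boundary of $\overline Y$. Thus $\mu(\tau,\mathcal K)$ lifts to $H^*_\Sigma(\mathcal G)$.

Over $Z\times C$ we have $E^W=F_1\oplus F_2(-y)$. Let $R=c_{\rm top}(\mathcal Hom(F_1,F_2))\in H^*(Z\times C)$, and let $R_x$ be its restriction to $Z\times\{x\}$. Up to sign both are monic in an equivariant parameter, so neither is a zero divisor.

By (7), the series $e_z$ of each summand of $\mathcal K$ is polynomial on the section $\Gamma$ belonging to the other. So the two polar parts in (8) have product zero, and each contributes as in (9). Interchanging $F_1$ and $F_2$ multiplies $R$ by $(-1)^{n_0^2}=(-1)^r$. Therefore
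$$\mu(\tau,\mathcal K)|_{Z\times C}=\big(\tau(F_1)-\tau(F_2)\big)\,R_x^{2g-2}R.\tag{11}$$

Apply Lemma 1 to the two projections of $\mathcal G_x\times_{X_2}\mathcal G$, and to the locus where both subspaces are fibres of the same $F_1$. This gives an isomorphism
$$H^*_\Sigma(\mathcal G)\cong H\otimes H^*(C),\qquad h'\mapsto h.$$
It commutes with pushforward to $X_2\times C$, and it satisfies $R_x\,h'|_{Z\times C}=R\,h|_{Z\times C}$.

Let $H_{\rm taut}\subset H$ consist of the classes whose pushforward to $X_2$ is tautological. Take for $h'$ a lift of $\mu(\tau,\mathcal K)\cdot c\cdot\operatorname{ch}W$, with $c$ tautological on $X_2$. The components of $h$ lie in $H_{\rm taut}$. By (11), they restrict on $Z$ to
$$R_x^{2g-1}\big(\tau(F_1)-\tau(F_2)\big)\,c(F_1\oplus F_2)\,\beta(F_1),\tag{12}$$
where $\beta$ is any component of $\operatorname{ch}$, including the constant one.

We claim that these classes span $R_x^{2g-1}I$. By Markman's theorem for $X_1$, the products $\tau(F_1)c(F_1\oplus F_2)$ span $H^*(Z)$. So the products $(\tau(F_1)-\tau(F_2))c(F_1\oplus F_2)$ span all classes that are anti-invariant under interchange of the factors.

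The ideal $I$ is generated by the differences $\beta_1-\beta_2$, where $\beta_i=\beta(F_i)$. If $f$ is invariant, then $(\beta_1-\beta_2)f$ is anti-invariant. If $f$ is anti-invariant, then
$$(\beta_1-\beta_2)f=2\beta_1f-(\beta_1+\beta_2)f,$$
and the last term is anti-invariant. This proves the claim.

Since $R_x^{2g-1}$ has degree $2r$, comparing dimensions with (10) gives:
$$H_{\rm taut}=H,\quad\text{and the restriction }H\to H^*(Z)\text{ is injective.}\tag{13}$$

Finally, consider the bundle of flags $\ell\subset W\subset E_x$. The preimage of $\Sigma_x$ in it maps bijectively onto $\mathcal S\subset\mathcal P_2$. By Lemma 1, $\pi_*H^*_{\mathcal S}(\mathcal P_2)$ is contained in the pushforward of $H$. Proposition 5 and (13) prove surjectivity for $m=2$.

### 4.4 The case $(n,d)=(3,0)$

Here $n_0=1$. Write $\mathcal S=S_1\sqcup S_2$. On the closed part $S_1$, the line $\ell$ is the fibre of a rank-one subobject. On $S_2$ it lies in a rank-two subobject, which is unique because the intersection of two would have rank one.

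Since morphisms have constant rank, $(*)$ holds for $S_1\subset\mathcal P_3$ and for $S_2\subset\mathcal P_3\setminus S_1$. The corresponding stacks of split objects are
$$Z_1=X_1\times X_2,\qquad Z_2=(\mathcal P_2\setminus\mathcal S)\times X_1.$$
In both cases write the split object as $F\oplus G$, of ranks 1 and 2. Thus $\ell=F_x$ on $Z_1$, and $\ell\subset G_x$ on $Z_2$.

For $n_0=1$ we have $(\mathcal G_x,\Sigma_x)=(\mathcal P_2,\mathcal S)$. So (13) shows that $H^*(\mathcal P_2)\to H^*(\mathcal P_2\setminus\mathcal S)$ is onto. Together with the case $m=2$, this gives:
$$H^*(Z_i)\text{ is spanned by products of classes }\tau(F)\text{ and tautological classes of }\mathcal P_3.\tag{14}$$

Put $R=c_2(\mathcal Hom(F,G))\in H^*(Z_i\times C)$ and
$$e_1=R_x^{2g-1},\qquad e_2=R_x^{2g-2}\,c_1\operatorname{Hom}(F_x,\ell),\qquad \psi=c_1\operatorname{Hom}(F_x,G_x/\ell).$$
The class $e_i$ is not a zero divisor on $Z_i$. Its degree is twice the virtual rank (2).

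**Lemma 6.** *Let $I_1\subset H^*(Z_1)$ be the ideal generated by the components of $R$. Let $I_2\subset H^*(Z_2)$ be the ideal generated by the components of $R$ and by $\psi$. Then $H^*_{S_1}(\mathcal P_3)$ and $H^*_{S_2}(\mathcal P_3\setminus S_1)$ have the same graded dimensions as $e_1I_1$ and $e_2I_2$ respectively.*

*Proof.* By Lemmas 2 and 3, it suffices to show that $H^*(Z_i)\to H^*(N^\vee_\times)$ is onto with kernel $I_i$.

For $i=1$, the stack $N^\vee_\times$ parametrises extensions $0\to F'\to G\to F\to0$. It contracts to $X_1\times X_1$, so its cohomology is free on the positive-degree components of $c_1(F)$ and $c_1(G)-c_1(F)$. The class $R$ vanishes on it, and the same components generate $H^*(Z_1)/I_1$. This proves the assertion.

For $i=2$, let $\Omega$ be the stack of extensions $0\to F\to G\to F'\to0$ with a line $\ell\ne F_x$ in $G_x$. It also contracts to $X_1\times X_1$. By the same reasoning, $H^*(\mathcal P_2\times X_1)\to H^*(\Omega)$ is onto, with kernel generated by $\psi$ and the components of $R$.

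Now $\Omega$ is the cone of Lemma 3 for $\mathcal S\subset\mathcal P_2$, and $\Omega_\times$ is the stack $N^\vee_\times$ for $S_2$. By (13), we get a map of short exact sequences
$$\begin{array}{ccccc}
0\to H^*_{\mathcal S}(\mathcal P_2)\otimes H^*(X_1)&\to&H^*(\mathcal P_2\times X_1)&\to&H^*(Z_2)\to0\\
\downarrow&&\downarrow&&\downarrow\\
0\to H^*(\Omega,\Omega_\times)&\to&H^*(\Omega)&\to&H^*(\Omega_\times)\to0.
\end{array}$$
The left arrow is onto by Lemma 3. By the snake lemma, the right arrow is onto and its kernel is the image of the middle kernel. This image is $I_2$. ∎

We now produce enough supported tautological classes. Since $H^0(K(y))=H^0(K)$, we may use in §4.2 the explicit compactification
$$\overline Y=C\times\mathrm{Pic}^0\times\mathbb P(\mathbb C\oplus H^0(K))\ni(y,L,[s:\varphi]).$$
For modifications $E_-\subset E\subset E_+$, define
$$\mathcal K(E_-,E_+)=R\Gamma\big[\mathcal Hom(L,E_-)\xrightarrow{\,s\theta-\varphi\,}\mathcal Hom(L,E_+)\otimes K\otimes\mathcal O(1)\big].$$

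For $s=0$ this has only $H^1$. For $s\ne0$, its $H^0$ consists of the Higgs maps $L\to E$ landing in $E_-$. Its $H^2$ is dual to the space of Higgs maps $E\to L$ extending to $E_+$. The proof of (8) applies unchanged to $\mathcal K(F,F(y))$ and $\mathcal K(F(-y),F)$.

Let $E^\ell=\ker(E\to E_x/\ell)$. Over $T=\mathcal P_3\times C$ take
$$\mathcal K_1=\mathcal K(E^\ell,E(y)),\qquad\mathcal K_2=\mathcal K(E(-y),E^\ell(x)),\qquad\mathcal K_3=\mathcal K(E^\ell,E^\ell(x)).$$
A map $E\to L$ extends to $E^\ell(x)$ exactly when it kills $\ell$. Hence $\mu(\tau,\mathcal K_1)$ is supported over $S_1$, while $\mu(\tau,\mathcal K_2)$ and $\mu(\tau,\mathcal K_3)$ are supported over $\mathcal S$.

Restrict $\mathcal K_1$ to $Z_1$, and $\mathcal K_2,\mathcal K_3$ to $Z_2$, setting $y=x$ for $\mathcal K_3$. In each case the $F$-summand is one of the complexes in (8), and the $G$-summand has only $H^1$. Formula (9) and GRR give
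$$\mu(\tau,\mathcal K_1)|_{Z_1\times C}=\pm\tau(F)\,e_1R,\qquad \mu(\tau,\mathcal K_2)|_{Z_2\times C}=\pm\tau(F)\,e_2R,\qquad \mu(\tau,\mathcal K_3)|_{Z_2}=\pm\tau(F)\,e_2\psi.$$

Take components and multiply by tautological classes of $\mathcal P_3$. By (14), the restrictions span $e_1I_1$ and $e_2I_2$. By Lemma 6, the supported lifts of these classes span $H^*_{S_1}(\mathcal P_3)$ and $H^*_{S_2}(\mathcal P_3\setminus S_1)$.

All these lifts are defined on the whole of $\mathcal P_3$. The exact sequence
$$H^*_{S_1}(\mathcal P_3)\to H^*_{\mathcal S}(\mathcal P_3)\to H^*_{S_2}(\mathcal P_3\setminus S_1)$$
therefore shows that the image of $H^*_{\mathcal S}(\mathcal P_3)$ in $H^*(\mathcal P_3)$ is tautological. By Proposition 5, $\kappa_{3,0}$ is surjective. With Markman's theorem for $m=1$, this proves Theorem A. ∎

## 5. Proof of Theorem B

Put $q=t^2$ and $N=(2g-2)n_0^2$. Let $p:X_m\to M_m$ be the map to the coarse moduli space, and put $\mathcal H_m=Rp_*\mathbb Q$. Let $\mathcal B_m$ be the BPS sheaf tensored with $H^*(B\mathbb G_m)$, shifted and twisted to agree with $\mathcal H_m$ on the stable locus. In particular $\mathcal B_1=\mathcal H_1$.

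We use four known results.

**(a)** $H^*(M_m,\mathcal B_m)$ is pure, with Poincaré series $Q_{mn_0}$ [KK].

**(b)** Near a polystable point $\bigoplus F_i^{\oplus v_i}$, the map $p$ and the BPS sheaf are étale locally those of the preprojective algebra of a quiver [D1, DHS]. Its Euler form is $\chi(v)=-(g-1)(\sum v_i\operatorname{rk}F_i)^2$. The stalk of $\mathcal H_m$ is $H^*(BG_v)$, where $G_v=\prod GL_{v_i}$. The stalk of $\mathcal B_m$ is pure of Tate type, with series $q^{1-\chi(v)}A_v(q^{-1})/(1-q)$, where $A_v$ is the Kac polynomial [D2].

**(c)** Cap product with the fundamental class maps the first stalk onto the second [DH, Theorem 1.1]. So the cohomology sheaves of $\mathcal B_m$ are quotients of those of $\mathcal H_m$.

**(d)** Hua's formula [Hua] states that
$$\sum_{v^1,v^2,\dots}q^{\sum_j\chi(v^j+v^{j+1}+\cdots)}\prod_jP_t(BG_{v^j})\,z^{jv^j}=\operatorname{Exp}\Big(\sum_{v\ne0}\frac{qA_v(q^{-1})}{1-q}z^v\Big).$$

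Let $*$ and $\mathrm{Sym}$ denote convolution and symmetric powers for the direct-sum maps, and let $\Delta_j(F)=F^{\oplus j}$. We claim that, in the two cases of Theorem B,
$$[\mathcal H_2]+q^N[\Delta_{2*}\mathcal B_1]=[\mathcal B_2]+q^N[\mathrm{Sym}^2\mathcal B_1],\tag{15}$$
$$[\mathcal H_3]+q^{2N}[\mathcal B_1*\Delta_{2*}\mathcal B_1]+q^{3N}[\Delta_{3*}\mathcal B_1]=[\mathcal B_3]+q^{2N}[\mathcal B_2*\mathcal B_1]+q^{3N}[\mathrm{Sym}^3\mathcal B_1].\tag{16}$$
These are identities between classes of graded local systems of Tate type, on each stratum of fixed polystable type.

The graded ranks agree by (b) and the coefficient of $z^v$ in (d). By (c), monodromy acts only by permuting stable summands of equal rank and multiplicity. It remains to compare the symmetric-group actions on the strata of $m$ distinct summands of class $\alpha$.

There the stalk of $\mathcal H_m$ is $\Lambda=\mathbb Q[u_1,\dots,u_m]$. Put $a_{ij}=(u_i-u_j)^N$, which equals $a_{ji}$ since $N$ is even. The stable locus of the local quiver stack, for a generic stability parameter, has cohomology $\Lambda/J_m$ by [HS], where
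$$J_2=(a_{12}),\qquad J_3=(a_{12}a_{13},\ a_{12}a_{23},\ a_{13}a_{23}).$$

The ideal $J_2$ is equivariantly $q^N\Lambda$. The ideal $J_3$ contains $(a_{12}a_{13}a_{23})\cong q^{3N}\Lambda$. Since the $a_{ij}$ are pairwise coprime, the quotient is equivariantly $q^{2N}\bigoplus_{i<j}\Lambda/(a_{ij})$. These are exactly the stalks of the decomposable terms on the right of (15) and (16).

By (c), restriction of Borel–Moore classes to that stable locus maps the stalk of $\mathcal B_m$ onto $\Lambda/J_m$, compatibly with the maps from $\Lambda$. The equality of graded ranks shows that this is an isomorphism. This proves the claim.

All the complexes above are equivariant for scaling the Higgs field. The Hitchin map is proper, so their cohomology equals that of their restrictions to the projective nilpotent cone. On that cone the weight series
$$\sum_{j,k}(-1)^{j+k}\dim\mathrm{Gr}^W_jH^k\;t^j$$
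is additive over strata and cohomology sheaves. Each coefficient receives only finitely many contributions. So (15) and (16) give identities of weight series.

By Theorem A, $H^*(X_m)$ is a quotient of the pure Hodge structure $H^*(\mathrm{Bun})$ in our two cases. All the other terms are pure by (a). So the weight series are Poincaré series, and (15) and (16) become the two formulas of Theorem B. ∎
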